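\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amss</br>ymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\operatorname{ind}}

\title{Knotted Lagrangian surfaces via inverted moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Lagrangian knot problem for closed surfaces in $\R^4$ up to unknotted summands: every smooth surface is isotopic to a Lagrangian one after a connected sum with standard projective planes. The construction stabilizes Legendrian links until their components can be filled and capped; one step uses an inverted saddle (cf \cite{gua}). We then determine exactly which groups are knot groups of Lagrangian surfaces in $\R^4$. As an application, each surface other than the torus that has a Lagrangian embedding in $\R^4$ has infinitely many smoothly distinct ones.
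\end{abstract}

\section{Introduction}

The \textit{Lagrangian knot problem} asks which smooth knot types of surfaces in a symplectic $4$-manifold contain a Lagrangian \cite{ep97}. The closed connected surfaces with a Lagrangian embedding in standard $\R^4$ are the torus and the non-orientable surfaces with $\chi=-4k$, $k\geq1$ \cite{giv,aud,she,nem}. Lagrangian tori in $\R^4$ are unknotted \cite{dgi} (cf \cite{lut}), and so are Lagrangian planes that are standard at infinity \cite{ep96}.

This leaves the non-orientable surfaces. Their normal Euler number must satisfy $e=-\chi$. To our knowledge, no other restriction on their knot types has been recorded, and neither has a knotted example.

Our first goal is to show that every knot type occurs, once unknotted summands are allowed. We use the weak cobordisms of Guadagni \cite{gua}, for which exactness is not required, and in Lemma \ref{lem:tube} the inverted saddle of that paper. The upper half of a closed surface consists of $0$-handles turned upside down, and we invert these at the cost of unknotted summands. Let $P_\pm$ be the standard projective planes, with $e(P_\pm)=\pm2$.

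\begin{thm}\label{thm:stable}
Let $F\subset\R^4$ be a closed connected surface. There is a $b_0$ such that, for all $b\geq b_0$, the surface $F\,\#\,aP_+\,\#\,bP_-$ is smoothly isotopic to a Lagrangian if and only if $a=3b-\chi(F)-e(F)$.
\end{thm}

The condition on $a$ is just $e=-\chi$. Adding $P_\pm$ forces the meridian to have order two in the \textit{knot group} $G(F)=\pi_1(\R^4\setminus F)$. We show that this loss is unavoidable, which gives a complete answer for groups:

\begin{thm}\label{thm:groups}
A group $G$ is the knot group of a closed connected Lagrangian surface in $\R^4$ if and only if $G\cong\Z$, or $G$ has a finite presentation
\begin{equation}\label{eq:wirt}
\langle\, x_1,\ldots,x_r \mid x_1^2=1,\ \ x_{j_s}=w_s\,x_{i_s}w_s^{-1}\ \ (1\leq s\leq q)\,\rangle
\end{equation}
in which the graph on $\{1,\ldots,r\}$ with edges $\{i_s,j_s\}$ is connected. In the second case the surface is non-orientable and $x_1$ can be taken to be a meridian.
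\end{thm}

For instance, every symmetric group of degree at least two is a Lagrangian knot group, and so is every finitely generated Coxeter group whose generators are all conjugate. In contrast, the meridian of a smooth non-orientable surface can have any even order, or infinite order \cite{yos}.

\begin{rmk}
Theorem \ref{thm:stable} is a stable result. We do not decide whether a given $F$ with $e=-\chi$ is itself isotopic to a Lagrangian, except when Proposition \ref{prop:meridian} or the Klein bottle theorem \cite{she,nem} rules this out.
\end{rmk}

We also control the topology of the surface. Recall that a Lagrangian in $\R^4$ is \textit{monotone} if its Liouville class is a positive multiple of its Maslov class.

\begin{thm}\label{thm:examples}
Let $k\geq1$ and let $N$ be the non-orientable surface with $\chi=-4k$.
\begin{enumerate}
\item For each $n\geq0$, there is a Lagrangian embedding $N\subset\R^4$ whose knot group is dihedral of order $4n+2$.
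\item If $k\geq2$, there are Lagrangian embeddings $N\subset\R^4$ whose knot groups need arbitrarily many generators.
\item If $k\geq3$, the embeddings in (2) can be chosen monotone.
\end{enumerate}
\end{thm}

So the torus is the only closed Lagrangian surface in $\R^4$ that cannot be knotted. Part (1) is elementary. Parts (2) and (3) iterate the explicit inverted concordance of \cite{gua}.

The closest earlier results concern surfaces with ends or singular points. Dimitroglou Rizell built knotted Lagrangian concordances between stabilized knots, and knotted Lagrangian tori in overtwisted symplectizations \cite{riz}; see also \cite{drg,gol}. Dimitroglou Rizell and Lawrence found knotted rationally convex surfaces in $\C^2$, which are Lagrangian in a singular sense \cite{drl}. Some closed knotted examples of unspecified genus can be assembled from \cite{riz}, the caps of Lin \cite{lin}, and the smoothings of Givental and Nemirovski--Siegel \cite{giv,ns}; see the last remark of this paper. What is new here is the realization of all knot types, the classification of the groups, and the optimal range of $\chi$ in Theorem \ref{thm:examples}(1).

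We leave two questions unanswered:
\begin{itemize}
\item can $b_0$ be bounded in terms of $\chi(F)$ alone?
\item is there a knotted monotone Lagrangian surface with $\chi=-4$?
\end{itemize}

\section{Preliminaries}

We identify $\R^4=\C^2$, with Liouville form $\lambda=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$. The sign of $e$ is chosen so that Lagrangians have $e=-\chi$, as in \cite{ns}.

\subsection{Knotted surfaces}

Let $T$ be the standard torus. A surface is \textbf{unknotted} if it is a connected sum of copies of $T$, $P_+$ and $P_-$. We write $\mu$ for a meridian, and use three facts.

\begin{itemize}
\item[(K1)] A non-orientable unknotted surface $N$ is isotopic to some $aP_+\#\,bP_-$ and has $G(N)=\Z/2$ \cite{hk,kam}. By van Kampen's theorem, $G(F\#N)=G(F)/\langle\!\langle\mu^2\rangle\!\rangle$.
\item[(K2)] A projective plane with one minimum, one saddle and one maximum is $P_\pm$ \cite{bs}. A torus obtained by adding a tube to the unknotted sphere is $T$ \cite{hk}.
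\item[(K3)] Every closed surface can be isotoped so that the radial function has first minima, then saddles, then maxima. It is then described by a \textbf{banded link}: a trivial link $\ell_-$, with bands that turn it into a trivial link $\ell_+$. The links $\ell_\pm$ are closed off by \textbf{trivial} (boundary-parallel) systems of disks. These are unique up to isotopy relative to the boundary, so the banded link determines the surface \cite{kss,liv,kam}.
\end{itemize}

\subsection{Weak cobordisms and front moves}

We use the weak cobordisms of \cite{gua}, without the orientability assumption.

\begin{defn}
A \textbf{weak Lagrangian cobordism} $\Lambda_-\prec\Lambda_+$ is a properly embedded Lagrangian surface in the symplectization of $(\R^3,dz-y\,dx)$ that agrees, outside a compact set, with the cylinders over the Legendrian links $\Lambda_-$ (below) and $\Lambda_+$ (above). It need not be exact or orientable. If $\Lambda_+=\emptyset$, it is a \textbf{cap}.
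\end{defn}

Standard $\R^3$ is the complement of a point in $S^3$, and the symplectization of $S^3$ is $\C^2\setminus\{0\}$. So a cobordism is also a Lagrangian in $\C^2\setminus\{0\}$ that is a cone near $0$ and near infinity. Cobordisms can be rescaled and concatenated.

Fronts will be written as words, read from left to right, with strands numbered from the top. The letter $l_i$ is a left cusp creating strands $i,i+1$. The letter $r_i$ is a right cusp joining these strands, and $\sigma_i$ is a crossing between them. Let $\Upsilon$ be the max-tb unknot, and set $U_{a,b}=S_+^aS_-^b(\Upsilon)$. The following are standard.

\begin{itemize}
\item[(L1)] A Legendrian isotopy yields an exact Lagrangian cobordism, smoothly isotopic to its trace \cite{cha}.
\item[(L2)] If $\Lambda_+$ is obtained from $\Lambda_-$ by deleting a subword $r_il_i$, there is an exact cobordism $\Lambda_-\prec\Lambda_+$ with a single \textbf{saddle}, along the planar band between the two cusps \cite{ehk}. Inserting $r_il_i$ is called \textbf{pinching}.
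\item[(L3)] Legendrian unknots are classified by $tb$ and $rot$, and each is some $U_{a,b}$ \cite{ef}.
\item[(L4)] Smoothly isotopic Legendrian links become Legendrian isotopic after stabilizing their components enough times \cite{ft}.
\end{itemize}

\subsection{Umbrella points}

An \textbf{umbrella point} of a Lagrangian surface is a point near which the surface is a cone over $U_{1,0}$, with either orientation (cf \cite{ns}). The smooth type of such a surface is defined by replacing each cone with a trivial disk.

\begin{lem}\label{lem:filling}
Let $\Lambda$ be a split union of unknots $U_{a_j,b_j}$ with $a_j+b_j\geq1$. The cone over $\Lambda$ can be changed inside a compact set into a trivial system of Lagrangian disks, with $\sum(a_j+b_j)$ umbrella points.
\end{lem}

\begin{proof}
The knot $U_{a,b}$ is a connected sum of $a+b$ suitably oriented copies of $U_{1,0}$. Connected sums are realized by (L2), and the corresponding bands join trivial disks into a trivial disk. So we may assume that each component $\Lambda_j$ is a copy of $U_{1,0}$. By (L1), we may also assume that the $\Lambda_j$ lie in disjoint open convex cones $V_j\subset\C^2$. It remains to separate the vertices.

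Pick a unit vector $v_j\in V_j$, and let $h_j$ be the linear Hamiltonian generating translation by $v_j$. Let $\beta$ be a cutoff function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Apply the time-one flow of $\beta(|z|/R)\,h_j(z)$ to the cone over $\Lambda_j$.

Points with $|z|\leq R-1$ are translated by $v_j$, so they land in $V_j$. Every point moves by an amount bounded independently of $R$. For large $R$, the points with $|z|\geq R-1$ therefore stay in $V_j$ too. The new cones are disjoint, and each is a trivial disk in its own $V_j$.
\end{proof}

The next lemma is the smoothing of \cite{giv} and \cite[\S4.3]{ns}, with a particular choice of flux.

\begin{lem}\label{lem:smoothing}
Let $\Sigma\subset\C^2$ be a closed Lagrangian surface with $p\geq1$ umbrella points. There is a smooth Lagrangian $L$ isotopic to the connected sum of $\Sigma$ with $p$ standard projective planes. If $\lambda$ is exact on the smooth part of $\Sigma$, then $L$ can be chosen monotone.
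\end{lem}

\begin{proof}
For $c\geq0$ let
$$M_c=\Big\{\Big(\sqrt{(\rho^2+c)/2}\;e^{2is},\ \rho\,e^{-is}\Big)\ \Big|\ \rho,s\in\R\Big\}.$$
Here $\lambda=\frac c2\,ds$, so $M_c$ is Lagrangian. For $c>0$ it is a M\"obius strip. Its core has action $\kappa=\pi c/2$ and Maslov index $1$, since the determinant of $(\partial_s,\partial_\rho)$ has phase $e^{is}$ up to a constant. The set $M_0$ is a cone over $U_{1,0}$ \cite[\S4.3]{ns}, and $M_c\to M_0$ smoothly away from the origin.

By (L1) we may assume that $\Sigma$ is a translate of $M_0$ near each umbrella point. Remove small balls around these points to get $\Sigma'$, and let $\eta$ be a closed $1$-form on $\Sigma'$ representing the Maslov class. Choose a Weinstein neighborhood in which the graph of a closed form $\theta$ has Liouville class $[\lambda|_{\Sigma'}]+[\theta]$.

Over a collar of each boundary circle, $M_c$ is the graph of a closed form $\theta_c$, and $\theta_c\to0$ as $c\to0$. That circle has Maslov index $2$, and its action is $0$ on $M_0$ and $2\kappa$ on $M_c$. Hence $\theta_c-\kappa\eta$ is exact on the collars. Cutting off its primitives extends $\theta_c$ to a small closed form on $\Sigma'$ in the class $\kappa[\eta]$. Its graph glues to the strips and gives $L$.

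The group $H_1(L)$ is generated by $H_1(\Sigma')$ and the cores. So if $\lambda|_{\Sigma'}$ is exact, the Liouville class of $L$ is $\kappa$ times its Maslov class. Finally, the radius has a single critical circle on $M_c$, which perturbs to one minimum and one saddle. By (K2), each strip contributes a summand $P_\pm$.
\end{proof}

\section{Caps from inverted moves}

A $0$-handle creates an unknot $\Upsilon$. To invert it we need caps for unknots, and the unknots that arise will be stabilized. We describe two ways to remove stabilizations. In both, the smooth type of a cobordism between unknots means that of the closed surface obtained by adding trivial disks.

\subsection{Inverting a saddle}

The first uses the inverted saddle of \cite[\S5.1]{gua}.

\begin{lem}\label{lem:tube}
There is a cobordism $U_{a+1,b+1}\prec U_{a,b}$ of smooth type $T$.
\end{lem}

\begin{proof}
Two consecutive type I Reidemeister moves on a strand of $U_{a,b}$ produce a right cusp facing a left cusp, with both upper branches oriented to the right. Numbering only the strands involved, this is the word $r_1l_1$.

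The word $Z=l_3r_2\,l_2r_1$ puts one downward zigzag on each of two parallel strands. The two branches of the cusp $r_1$ are oppositely oriented, so replacing $r_1l_1$ by $Z\,r_1l_1$ gives $U_{a+1,b+1}$. Apply (L2) twice, first deleting $r_1l_1$ and then $r_2l_2$:
$$Z\,r_1l_1\ \prec\ Z\ \prec\ l_3r_1.$$
The tangle $l_3r_1$ is isotopic to $r_1l_1$, so the top end is $U_{a,b}$.

Both bands are planar and orientable. Once the zigzags are straightened, the second band is dual to the first. The cobordism is thus a product with a tube attached, and (K2) applies.
\end{proof}

\begin{prop}\label{prop:cap}
For every $n\geq0$, the unknot $U_{n,n}$ has a cap which is a trivial disk summed with $n+1$ copies of $T$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tube} it suffices to cap $\Upsilon$. Take a product torus in $\C^2$, and move it by a Hamiltonian isotopy so that it agrees with a Lagrangian plane near $0$. Away from $0$, it is a (non-exact) cap of $\Upsilon$ in the symplectization of $S^3$. Its radial projection to $S^3$ misses a point, so it lies in the symplectization of $\R^3$.
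\end{proof}

\subsection{Adding a crosscap}

The second is a non-orientable saddle; moves of this kind appear in \cite{ns,cst}.

\begin{lem}\label{lem:crosscap}
There is an exact cobordism $U_{a+2,b+1}\prec U_{a,b}$ of smooth type $P_\pm$.
\end{lem}

\begin{proof}
A type I move inserts $l_2\sigma_1r_2$ in a strand oriented to the right. Pinch just before the crossing to get $l_2r_1l_1\sigma_1r_2$. This is a single unknotted arc. It has three downward cusps, one upward cusp and one negative crossing. So $tb$ drops by $3$ and $rot$ rises by $1$, and the pinched knot is $U_{a+2,b+1}$ by (L3). One saddle between two knots is non-orientable, and (K2) gives the smooth type.
\end{proof}

\begin{lem}\label{lem:stabilize}
If $L\subset\R^4$ is a closed connected Lagrangian, then $L\,\#\,3P_+\,\#\,P_-$ is isotopic to a Lagrangian.
\end{lem}

\begin{proof}
Make $L$ flat near a point, so that it is a cone over $\Upsilon$ there. Insert the cobordism $U_{2,1}\prec\Upsilon$ of Lemma \ref{lem:crosscap}, and below it the disk of Lemma \ref{lem:filling}. Then smooth the three umbrella points. This adds four standard projective planes. The equation $e=-\chi$ holds before and after, so exactly three of them are $P_+$.
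\end{proof}

\section{Closed Lagrangians from banded links}

We first allow umbrella points. In this setting orientable summands suffice.

\begin{prop}\label{prop:singular}
For every closed connected surface $F\subset\R^4$ there is a $g$ such that $F\,\#\,gT$ is the smooth type of a Lagrangian surface with umbrella points. There is at least one such point.
\end{prop}

\begin{proof}
Describe $F$ by a banded link as in (K3), and view the bands from $\ell_+$. Shrink each band, pushing its twists into the link. Then $\ell_+$ looks like two horizontal Legendrian strands near each band, with the band lying flat between them in the front. Approximate the rest of $\ell_+$ by Legendrian arcs to get $\Lambda_+$. Pinching at all the bands gives a link $\Lambda_-$, and (L2) gives a cobordism $\Lambda_-\prec\Lambda_+$ that realizes the banded link.

Every component of $\Lambda_+$ or $\Lambda_-$ contains an arc away from the bands, and this arc belongs to both links. Stabilizing such an arc in both links leaves the cobordism intact. The links $\Lambda_\pm$ are smoothly trivial. So by (L4), after enough such stabilizations, each is Legendrian isotopic to a split union of unknots $U_{a,b}$. This remains true after further stabilizations. We use them to arrange that:
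\begin{itemize}
\item every component of $\Lambda_-$ has $a+b\geq1$;
\item every component of $\Lambda_+$ has $a=b$.
\end{itemize}

Below the saddles, attach the cobordism of a Legendrian isotopy from the split link, followed by the disks of Lemma \ref{lem:filling}. Together they form a trivial system of disks for $\Lambda_-$.

Above the saddles, attach the cobordism of a Legendrian isotopy to the split link, and cap each component using Proposition \ref{prop:cap}. The contact dilation $(x,y,z)\mapsto(sx,sy,s^2z)$ shrinks the projection of each cap into its own ball of $\R^3$, so the caps are disjoint. This upper part is a trivial system of disks for $\Lambda_+$, with summands $T$.

By (K3), the resulting closed surface is $F\,\#\,gT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The surface $F\,\#\,aP_+\,\#\,bP_-$ has normal Euler number $e(F)+2a-2b$ and Euler characteristic $\chi(F)-a-b$. So $e=-\chi$ is equivalent to $a=3b-\chi(F)-e(F)$, and the condition is necessary.

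Apply Lemma \ref{lem:smoothing} to the surface of Proposition \ref{prop:singular}. The result is a Lagrangian isotopic to $F\#N$, with $N$ unknotted and non-orientable. By (K1), $N=a_0P_+\#\,b_0P_-$ for some $a_0,b_0$, which must satisfy the condition. Lemma \ref{lem:stabilize} changes $(a,b)$ by $(3,1)$, so it reaches every solution with $b\geq b_0$.
\end{proof}

\section{Knot groups}

\subsection{The meridian is an involution}

Proposition \ref{prop:singular} realizes the group of every smooth surface. It is the smoothing that kills $\mu^2$, and we now show that no other construction can avoid this. The proof adapts the neck-stretching argument of Viterbo (cf \cite[Theorem 1.7.5]{egh}) and Cieliebak--Mohnke \cite{cm}.

\begin{prop}\label{prop:meridian}
If $L\subset\R^4$ is a closed, connected, non-orientable Lagrangian, then $\mu^2=1$ in $G(L)$.
\end{prop}

\begin{proof}
Rescale $L$ into a Darboux ball of $\C P^2$; then $\pi_1(\C P^2\setminus L)=G(L)$. Since $\chi(L)<0$, we can choose a hyperbolic metric on $L$. Let $Y=S^*L$ be the boundary of a Weinstein neighborhood. Its Reeb orbits are the lifts of closed geodesics. These are nondegenerate, have Morse index $0$, and are not contractible in $L$.

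Choose generic compatible almost complex structures with cylindrical ends on the completions $T^*L$ and $\C P^2\setminus L$. We claim that some holomorphic plane in $\C P^2\setminus L$ is asymptotic to the lift $\tilde\gamma$ of an orientation-reversing geodesic.

The claim implies the proposition. The circle bundle $Y\to L$ is non-orientable along such a geodesic, so $\tilde\gamma\mu\tilde\gamma^{-1}=\mu^{-1}$ in $\pi_1(Y)$. The plane shows that $\tilde\gamma$ is trivial in $G(L)$, whence $\mu=\mu^{-1}$.

\textit{Indices.} Let $u$ be a holomorphic sphere with $k(u)$ punctures. If $u$ lies in $\C P^2\setminus L$, it compactifies to a surface with boundary on $L$, and we let $m(u)$ be its Maslov index. If $u$ lies in $T^*L$ or $\R\times Y$, set $m(u)=0$. Since all Morse indices vanish, the Fredholm index is
$$\ind(u)=k(u)-2+m(u)$$
(cf \cite[\S\S2--3]{cm}). If $u$ is a $d$-fold cover of $u'$, then $m(u)=d\,m(u')$, and Riemann--Hurwitz gives $k(u)-2\geq d\,(k(u')-2)$. Thus $\ind(u)\geq d\ind(u')$.

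Simple curves in $\C P^2\setminus L$ are regular, so every curve there has $\ind\geq0$. There are no planes in $T^*L$ or $\R\times Y$, because no geodesic is contractible. So curves in these levels have $k\geq2$, and again $\ind\geq0$.

\textit{The building.} Fix a generic point $p$ inside the Weinstein neighborhood. By Sard's theorem, every simple curve in $T^*L$ through $p$ has index at least $2$. So every curve through $p$ has $k\geq4$ and $\ind\geq2$.

Stretch the neck along $Y$. For each neck length there is a holomorphic sphere of degree one through $p$. A subsequence converges to a holomorphic building of genus zero \cite{behwz}. The building has no nodes: a node would split it into two closed cycles of positive area, which is impossible in degree one.

The components are therefore the vertices of a tree, whose edges are the matched punctures. For a tree, $\sum(k(u)-2)=-2$. Also $\sum m(u)=6$, the Maslov index of a line. Hence
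\begin{equation}\label{eq:index}
\sum_u\ind(u)=4.
\end{equation}
The component through $p$ has at least four punctures, so the tree has at least four leaves. Each leaf is a plane in $\C P^2\setminus L$.

Suppose the claim is false. Then each of these planes has even Maslov index, since the parity of the Maslov index is the value of $w_1(L)$ on the boundary. Its index $m-1$ is then odd and non-negative, so it is at least $1$. The four leaves and the component through $p$ contribute at least $4+2=6$ to \eqref{eq:index}, a contradiction.
\end{proof}

\subsection{Realizing the groups}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
An orientable closed Lagrangian in $\R^4$ is a torus. It is unknotted by \cite{dgi}, so its group is $\Z$.

Let $L$ be non-orientable. A banded link for $L$ gives a presentation of $G(L)$ with one meridional generator for each minimum, and one relation $x_j^{\pm1}=w\,x_iw^{-1}$ for each saddle. The graph of these relations is connected because $L$ is. By Proposition \ref{prop:meridian} we may add the relation $x_1^2=1$. Then all generators are involutions, so the signs can be dropped. This is a presentation of the form \eqref{eq:wirt}.

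Conversely, let $G$ be given by \eqref{eq:wirt}. Take $r$ unknotted, unlinked spheres with meridians $x_1,\ldots,x_r$. For each $s$, join sphere $i_s$ to sphere $j_s$ by an orientable tube following the word $w_s$. This gives a connected surface $F$, whose group has the presentation \eqref{eq:wirt} without the relation $x_1^2=1$ \cite{yaj}. By Theorem \ref{thm:stable}, $F\#N$ is isotopic to a Lagrangian for some non-orientable unknotted $N$. By (K1), its group is $G$.
\end{proof}

\section{The main examples}

\subsection{Dihedral groups in minimal genus}

Here we combine a finger move with Lagrangian surgery \cite{pol}, guiding the finger along a nontrivial arc.

\begin{proof}[Proof of Theorem \ref{thm:examples}(1)]
By Lemma \ref{lem:stabilize} and (K1), it suffices to treat $k=1$.

Let $T_1,T_2$ be product tori in disjoint balls. The group of their complement is free on their meridians $x,y$. Fix a word $w$ in $x,y$. Choose an embedded arc from $T_1$ to $T_2$ such that the meridians at its two ends, joined along the arc, are $wxw^{-1}$ and $y$.

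The arc is isotropic. By the neighborhood theorem, applied relative to standard charts at its endpoints, it has a Darboux neighborhood
$$B=\{|q_1|,|q_2|,|p_2|<\delta,\ \ -\delta<p_1<1+\delta\}$$
in which $T_2=\{p=0\}$, $T_1=\{p=(1,0)\}$, and the arc lies on the $p_1$-axis. We may take $\delta<1$.

Choose functions $g,h\geq0$ with compact support in $(-\delta,\delta)$ such that:
\begin{itemize}
\item $h$ has a nondegenerate maximum $h(0)=1$, and no other critical point where $h>0$;
\item $g'$ has a nondegenerate maximum of value $1$, and no other critical point where $g'\geq\frac12$;
\item $g'>-\delta/3$ and $\max g\cdot\max|h'|<\delta/2$.
\end{itemize}
Deform $T_1\cap B$ through the graphs of $d\big(q_1-t\,g(q_1)h(q_2)\big)$, for $0\leq t\leq1+\delta/2$. These graphs stay in $B$. At an intersection with $T_2$ we have $t\,g'h=1$, hence $g>0$, hence $q_2=0$ and $g'(q_1)=1/t$. So exactly one pair of transverse double points is born. Smoothly, this is a finger move along the arc.

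Perform Lagrangian surgery at both double points. We get an embedded connected Lagrangian $L$ with $\chi=-4$, which must be non-orientable. Since $T_1,T_2$ are orientable, the connected surface $M=L\cap B$ is non-orientable too.

After the finger move, the complement in $B$ has group $\Z^2$, generated by the two meridians \cite{cas}. Each surgery replaces two transverse disks by a Hopf annulus, and so identifies these meridians up to inversion. Thus $\pi_1(B\setminus M)$ is cyclic, and it is $\Z/2$ because $M$ is non-orientable. By van Kampen's theorem,
$$G(L)=\langle\,x,y\mid wxw^{-1}=y,\ y^2=1\,\rangle.$$
For $w=(xy)^n$ this is $\langle x,y\mid x^2,\,y^2,\,(xy)^{2n+1}\rangle$, the dihedral group of order $4n+2$.
\end{proof}

\subsection{Iterating an inverted concordance}

A tube adds to the genus each time it is used, but a concordance can be repeated at no cost. We use the following results:
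\begin{itemize}
\item There is a Legendrian $m(9_{46})$ knot $K$ with a concordance $\Upsilon\prec K$, made of one $0$-handle and one saddle. There is also a Lagrangian concordance $S_+^4S_-(K)\prec U_{4,1}$, made of one saddle cutting the same band and one maximum \cite[Theorem 1.2 and \S6]{gua}.
\item A Lagrangian concordance can be stabilized at both ends without changing its smooth type (a case of the satellite construction in \cite{cns}).
\item The unknot $U_{1,1}$ has an exact cap of genus two \cite{lin}.
\end{itemize}
Composing the two concordances gives a Lagrangian concordance $C:U_{a,b}\prec U_{a,b}$ for all $a\geq4$, $b\geq1$. Let $Q$ be the $2$-knot obtained by closing $C$ with trivial disks.

A \textbf{coloring} of a surface is a homomorphism from the group of its complement to the symmetric group $\mathfrak S_3$ that sends meridians to transpositions.

\begin{lem}\label{lem:color}
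For every closed connected surface $N$, the group of $\,nQ\,\#\,N$ needs at least $n$ generators.
\end{lem}

\begin{proof}
The concordance $\Upsilon\prec K$ gives a ribbon disk for $K$. The first homology of its double branched cover has order $\sqrt{\det K}=3$, so the disk has a surjective coloring. On $K$, this coloring gives the same transposition to the two edges of the band. It therefore extends over the saddle of the second concordance. Maxima impose no relations, so $Q$ has a surjective coloring.

Fix a transposition $\tau$. Then $Q$ has at least three colorings with $\mu\mapsto\tau$: the one with image $\langle\tau\rangle$, a surjective one, and its conjugate by $\tau$. The surface $N$ has at least one. By van Kampen's theorem, $nQ\#N$ has at least $3^n$ colorings.

The sign of the image of a loop is its linking number with the surface modulo $2$. So each generator has three possible images, and a knot group with $r$ generators has at most $3^r$ colorings.
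\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(2) and (3)]
For (2), let $(a,b)=(2k,k)$, so that $a\geq4$. Stack the following, from bottom to top:
\begin{itemize}
\item the disk of Lemma \ref{lem:filling} for $U_{a,b}$;
\item $n$ copies of $C$;
\item $k$ cobordisms from Lemma \ref{lem:crosscap}, ending at $\Upsilon$;
\item the genus one cap of $\Upsilon$ from Proposition \ref{prop:cap}.
\end{itemize}
Smooth the $3k$ umbrella points by Lemma \ref{lem:smoothing}. The result is a Lagrangian $L_n$ with
$$\chi(L_n)=(1-3k)-k-1=-4k.$$
The pieces meet along unknots, so $L_n$ is the connected sum of $n$ copies of $Q$ and one other surface. By Lemma \ref{lem:color}, $G(L_n)$ needs at least $n$ generators.

For (3), let $(a,b)=(2k-1,k)$, so that $a\geq5$. Use the same stack, but with $k-1$ cobordisms from Lemma \ref{lem:crosscap}, ending at $U_{1,1}$, and with Lin's cap on top. There are now $3k-1$ umbrella points, and after smoothing
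$$\chi(L_n)=(2-3k)-(k-1)-3=-4k.$$
Before smoothing, $\lambda$ is exact on every piece. Consecutive pieces meet along a single circle, so $\lambda$ is exact on the whole smooth part. Lemma \ref{lem:smoothing} then makes $L_n$ monotone, and Lemma \ref{lem:color} applies as before.
\end{proof}

\begin{rmk}
Only the explicit bounds $k\geq2$ and $k\geq3$ depend on the count of stabilizations in \cite{gua}. One can instead take for $C$ a self-concordance of a stabilized unknot whose complement has the trefoil group, as constructed in \cite[\S3]{riz}. The same proof then gives (2) and (3) for all sufficiently large $k$.
\end{rmk}

\end{document}
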